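# Convex minimizers of Dirichlet eigenvalues: finitely many segments and sharp regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $k$, a planar convex set minimizing the $k$-th Dirichlet eigenvalue at given area is bounded by finitely many segments and finitely many analytic arcs, and is of class $C^{1,1/2}$. The exponent is optimal. This settles the planar case of the regularity problem for convex spectral minimizers. The result holds for general functions of the eigenvalues, the perimeter and an analytically weighted area. In every dimension we show that the normal of a minimizer has modulus of continuity $1/|\log r|$. For $C^\infty$ weights this modulus is optimal already in the plane, so analyticity cannot be dropped from the planar theorem.

## 1. Introduction

Let $\lambda_1\le\lambda_2\le\cdots$ be the Dirichlet eigenvalues and $P$ the perimeter. Our model problem is
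$$\min\{\lambda_k(\Omega):\ \Omega\subset\mathbb R^n\text{ convex},\ |\Omega|=1\}.\tag{1}$$
The case $n=k=2$ goes back to Troesch [T] and was studied by Henrot and Oudet [HO].

### Previous results

Lamboley, Novruzi and Pierre [LNP] treated planar convex minimizers of functionals in which the perimeter dominates. These are $C^{1,1}$ if $P$ has a positive coefficient and polygonal if it has a negative one. Lamboley and Prunier [LP] extended the $C^{1,1}$ theorem to all dimensions. Without perimeter, the polygonal side was later treated in [LNP2].

For (1), the best general regularity result is Bucur's theorem that minimizers are $C^1$ [B]. For $n=k=2$, Lamboley [L, Theorem 1.1] proved:

> *If the boundary of a minimizer contains only finitely many segments, then it is $C^{1,1/2}$ and is not $C^{1,1/2+\varepsilon}$ for any $\varepsilon>0$.*

He also pointed out that the count of segments in [HO] is incomplete, and that it was not known whether the boundary contains even one strictly convex arc. The sharp regularity in (1) is recorded as an open problem in [LP, §1], with $C^{1,1/2}$ as the expected answer.

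### New results

Let $q>0$ be continuous on $\mathbb R^n$, put $V(\Omega)=\int_\Omega q$, and let
$$J(\Omega)=F\big(V(\Omega),P(\Omega),\lambda_1(\Omega),\dots,\lambda_k(\Omega)\big).$$
A *local minimizer* is a bounded open convex set that minimizes $J$ among convex sets close to it in the Hausdorff distance. We assume that, near the values taken at this set,
$$F\in C^1,\qquad \partial_VF>0,\qquad \partial_PF\ge0.\tag{H}$$
Thus $F$ need not depend on $P$. We assume nothing about the signs of $\partial_{\lambda_j}F$ or the multiplicities of the eigenvalues.

**Theorem A.** *Let $n=2$, let $q$ be real-analytic, and let $\Omega$ be a local minimizer satisfying (H). Then $\partial\Omega$ is the union of finitely many segments and finitely many strictly convex arcs, each real-analytic in its interior. Moreover $\partial\Omega$ is $C^{1,1/2}$.*

By scaling, (1) amounts to minimizing $|\Omega|\lambda_k(\Omega)^{n/2}$. Theorem A and the quoted result of [L] therefore give the following.

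**Corollary.** *For every $k$, every planar solution of (1) is piecewise analytic and $C^{1,1/2}$. For $k=2$ it is not $C^{1,1/2+\varepsilon}$ for any $\varepsilon>0$.*

When $\partial_PF>0$, Theorem A adds finiteness of the number of segments, and piecewise analyticity, to the known $C^{1,1}$ regularity.

**Theorem B.** *Let $n\ge2$ and let $\Omega$ be a local minimizer satisfying (H). Then $\partial\Omega$ is $C^1$, and its outer normal satisfies*
$$|\nu(x)-\nu(y)|\le \frac{C}{\log(1/|x-y|)}\qquad\text{for }0<|x-y|<\tfrac12 .$$

**Theorem C.** *Let $\omega$ be a modulus of continuity with $\omega(r)\log(1/r)\to0$ as $r\to0$. There exist a positive $q\in C^\infty(\mathbb R^2)$ and a strict local minimizer $\Omega$ of $\lambda_1(\Omega)+\int_\Omega q$ such that*
$$[\Omega]_\omega:=\sup_{x\ne y\in\partial\Omega}\frac{|\nu(x)-\nu(y)|}{\omega(|x-y|)}=\infty .$$
*In particular, $\partial\Omega$ can fail to be $C^{1,\alpha}$ for every $\alpha>0$.*

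We do not decide whether solutions of (1) are $C^{1,1/2}$ for $n\geq3$, nor do we determine the number of segments.

### Method

In conformal coordinates, the logarithm of the boundary gradient is minus the logarithmic potential of the curvature, plus a smoother term. The potential is convex on each segment, yet optimality forces the gradient to have a local minimum there. If such minima accumulate, an induction shows that the curvature vanishes to infinite order at the limit point. Unique continuation then makes the boundary straight near that point, a contradiction.

The induction is modelled on the division by zeros of nonpositive type in the Krein–Langer theory of generalized Nevanlinna functions. The unique continuation combines Vekua's Riemann function [V] with the positivity argument behind the local Hopf lemma [BR]. The multiplier in §3 comes from [LN, LNP], and the analysis of a single junction follows [L]. The proof of Theorem B makes the cutting argument of [B] quantitative.

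We use freely that eigenfunctions of convex domains belong to $H^2\cap W^{1,\infty}$, Hadamard's formula [HP], and standard boundary properties of conformal maps [Po].

## 2. Proof of Theorem B

Let $x_1,x_2\in\partial\Omega$ satisfy $|x_1-x_2|\le r$, with $r$ small. Let $\nu_1,\nu_2$ be outer unit normals at these points, making an angle $m\in(0,\pi/3]$. We prove $m\le C/\log(1/r)$. All constants are independent of $x_i,\nu_i,r$.

Put $d_i(x)=(x_i-x)\cdot\nu_i$, $d=\min(d_1,d_2)$ and $\ell=d_1+d_2$. The set $\Omega$ lies in the wedge $\{d>0\}$ of opening $\pi-m$. Let $(\varrho,\phi)$ be polar coordinates about its edge, with $\phi=0$ on the bisector. Set $\gamma=\pi/(\pi-m)\in(1,3/2]$. In the wedge, the harmonic function $h=\varrho^\gamma\cos\gamma\phi$ satisfies
$$\varrho^{\gamma-1}d\le h\le\gamma\varrho^{\gamma-1}d,\qquad\text{and}\qquad \ell\ge\varrho\sin m .$$
With $D=\operatorname{diam}\Omega$ we have $d_i\le\min(\varrho,D)\le D^{2-\gamma}\varrho^{\gamma-1}$ in $\Omega$. So $D^{2-\gamma}h-d_1d_2$ is nonnegative in $\Omega$, and its Laplacian is $-2\cos m\le-1$. By the maximum principle, orthonormal eigenfunctions $u_1,\dots,u_k$ satisfy
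$$|u_j|\le Ch\le C(\sin m)^{1-\gamma}\ell^\gamma\le C\ell^\gamma.\tag{2}$$

Let $E_s=\Omega\cap\{\ell<s\}$ and $\Omega'=\Omega\cap\{\ell>2r\}$. The convex set $\Omega'$ contains all points of $\Omega$ at distance more than $r$ from $\partial\Omega$, so it is a competitor. Since $\ell(x_1)\le r$, the homothety with centre $x_1$ and ratio $1/4$ maps $E_{4r}$ into $E_{2r}$. Hence $0<|E_{4r}|\le4^n|E_{2r}|$.

Take a cutoff $\chi$ with $\chi=0$ on $E_{2r}$, $\chi=1$ outside $E_{4r}$, and $|\nabla\chi|\le1/r$. For $u$ in the span of the $u_j$,
$$\int|\nabla(\chi u)|^2=\int\chi^2u(-\Delta u)+\int|\nabla\chi|^2u^2 .$$
The min–max principle and (2) give
$$0\le\lambda_j(\Omega')-\lambda_j(\Omega)\le Cr^{2\gamma-2}|E_{2r}|\qquad(j\le k).$$
Also $P(\Omega')\le P(\Omega)$ and $V(\Omega')\le V(\Omega)-c|E_{2r}|$. Minimality and (H) force $r^{2\gamma-2}\ge c$. Since $\gamma-1\ge m/\pi$, this is the desired bound.

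Taking $x_1=x_2$ and $r\to0$ shows that every normal cone is a ray. So $\partial\Omega$ is $C^1$, and the restriction $m\le\pi/3$ holds automatically for nearby points. ∎

## 3. First-order conditions

From now on $n=2$. Divide $F$ by a constant so that $\partial_VF=1$ at $\Omega$, and put $b=\partial_PF\ge0$ there.

Choose an origin in $\Omega$ and write $\Omega=\Omega_p=\{re^{i\theta}:r<1/p(\theta)\}$. Convexity means that $\kappa_p=p''+p$ is a nonnegative measure. By Theorem B it has no atoms. We identify $\partial\Omega$ with the circle through $\theta$ and put $S=\operatorname{supp}\kappa_p$. The components of $\partial\Omega\setminus S$ are the maximal open segments, which we call *gaps*.

**Proposition 1.** *There are finitely many real eigenfunctions $u_i$, not necessarily normalized, and signs $\epsilon_i=\pm1$ with the following property. Put $G=\sum_i\epsilon_i|\nabla u_i|^2$ on $\partial\Omega$. Then some periodic $Z\in W^{2,\infty}$ satisfies*
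$$Z''+Z=(G-q-b\,\mathfrak k)\,p^{-3},\qquad Z\ge0,\qquad Z=0\text{ on }S.\tag{3}$$
*Here $\mathfrak k$ is the curvature, which is bounded if $b>0$; the term is absent if $b=0$. Moreover:*

1. *$G=q+b\,\mathfrak k$ almost everywhere on $S$;*
2. *every gap contains a local minimum point of $G/q$;*
3. *every neighbourhood of a point of $S$ contains a set of positive length on which $G\ge q$.*

*Proof.* Let $\mathcal C$ be the convex cone of Lipschitz $v$ such that $v''+v\ge-C\kappa_p$ for some $C$. For $v\in\mathcal C$, the set $\Omega_{p+tv}$ is convex for small $t>0$. The right derivatives at $t=0$ are
$$\dot V=-\int qp^{-3}v\,d\theta,\qquad \dot P=-\int v\,(p^2+p'^2)^{-3/2}\,d\kappa_p .$$
The ordered eigenvalues issuing from an eigenspace $X$ have as right derivatives the ordered eigenvalues of the quadratic form
$$M_X[u]=\int|\nabla u|^2p^{-3}v\,d\theta,\qquad u\in X.$$
So the right derivative of $J$ is $\dot V+b\dot P+\Phi((M_X)_X)$, with $\Phi$ Lipschitz and $\Phi(0)=0$.

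The triples $(\dot V,\dot P,(M_X)_X)$ form a convex cone in a finite-dimensional space, and on this cone the derivative is minimal at $0$. By Clarke's multiplier rule [C, §2.4], there are symmetric matrices $Y_X$ such that
$$\dot V+b\dot P+\sum_X\operatorname{tr}(Y_XM_X)\ge0\qquad(v\in\mathcal C).$$
Diagonalizing the $Y_X$ produces $G$. Thus the measure
$$\mathcal T=(G-q)p^{-3}d\theta-b(p^2+p'^2)^{-3/2}\kappa_p$$
is nonnegative on $\mathcal C$.

Since $\mathcal T$ annihilates $\cos$ and $\sin$, we can write $\mathcal T=Z''+Z$ with $Z$ Lipschitz. Then $\int Z\,d\kappa\ge0$ for every measure $\kappa\ge0$ with $\int e^{i\theta}d\kappa=0$. Hence the convex envelope on the unit disc of $e^{i\theta}\mapsto Z(\theta)$ is nonnegative at the centre. Subtracting the linear part of a supporting function there, we arrange $Z\ge0$. Taking $v=-p$ gives $Z=0$ on $S$.

The measure $Z''$ is nonnegative on $\{Z=0\}$. Indeed, test it against $\varphi\,(1-Z/\varepsilon)_+$ with $\varphi\ge0$ and let $\varepsilon\to0$, as in [LNP, §3.1]. Therefore $b\kappa_p\le C\,d\theta$. This proves (3) and $Z\in W^{2,\infty}$. Since $Z''=0$ a.e. on $\{Z=0\}$, item 1 follows.

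On a gap, $G$ is smooth by reflection. In arclength $s$, equation (3) becomes $(Z/p)_{ss}=c\,(G-q)$ with a constant $c>0$. The function $Z/p$ is nonnegative, and it vanishes with its derivative at both ends. So $G-q$ has mean zero and takes nonnegative values, on sets of positive length, arbitrarily near each end. Either $G\equiv q$, or $G/q$ takes a value below $1$ between two values at least $1$. This proves item 2 and, together with item 1, item 3. ∎

## 4. Conformal coordinates

Fix a point of $S$. Take new Cartesian coordinates in which this point is $0$, the tangent is the real axis, and $\Omega$ lies above it. Let $f$ map the half-plane $\{\zeta=\xi+i\eta:\eta>0\}$ conformally onto $\Omega$, with $f(0)=0$. We work near $\zeta=0$; the letters $x,y$ denote real points.

The tangent angle $\Theta(x)=\arg f'(x)$ is continuous and nondecreasing, with $\Theta(0)=0$. Let $\mu$ be the restriction of $d\Theta/\pi$ to $[-1,1]$. It has no atoms, and $0\in\operatorname{supp}\mu$. Schwarz reflection gives
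$$\frac{f''}{f'}(\zeta)=T_0(\zeta)+\int\frac{d\mu(y)}{y-\zeta},\tag{4}$$
where $T_0$ is holomorphic near $0$ and real on the real axis. Thus $\log|f'|$, extended evenly in $\eta$, differs by a harmonic function from
$$U(\zeta)=-\int\log|\zeta-y|\,d\mu(y).$$
This defines $|f'|$ as a lower semicontinuous function on a full neighbourhood of $0$.

Extend $v_i=u_i\circ f$ oddly in $\eta$. If $\lambda$ is the eigenvalue of $u_i$, then
$$-\Delta v_i=\lambda|f'|^2v_i.\tag{5}$$
Put $\alpha_i(x)=\partial_\eta v_i(x,0)$ and $A=\sum_i\epsilon_i\alpha_i^2$.

**Lemma 2.** *Near $0$, the function $\log f'$ is bounded, $v_i\in C^{2,\gamma}$ for all $\gamma<1$, and $A>0$. Moreover $A=|f'|^2\,G\circ f$ almost everywhere on the axis, and everywhere on the gaps.*

*Proof.* Since $\mu$ has no atoms, Jensen's inequality gives $e^U\in L^s_{\rm loc}$ for every $s<\infty$. By (5), $v_i\in C^1$, so $A$ is continuous.

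The formula for $A$ is the boundary limit of the chain rule. To justify the limit, note that $\partial_zu_i$ is a bounded holomorphic function plus a continuous one, so it has nontangential limits a.e. Also, $f$ preserves angles and null sets at the $C^1$ boundary.

Item 3 of Proposition 1 and lower semicontinuity give
$$|f'(x)|^2\le A(x)/q(f(x))\qquad(x\in\operatorname{supp}\mu\text{ near }0).$$
So $A(0)>0$, and $U$ is bounded on $\operatorname{supp}\mu$ near $0$. If $x$ is a point of $\operatorname{supp}\mu$ nearest to $\zeta$, then $|x-y|\le2|\zeta-y|$ on the support. Hence $U(\zeta)\le U(x)+\|\mu\|\log2$, and $\log f'$ is bounded.

Finally $|f''|\le C/|\eta|$ and $|v_i|\le C|\eta|$. So the right side of (5) is Lipschitz, and $v_i\in C^{2,\gamma}$. ∎

In particular $f$ is bi-Lipschitz near $0$, and $G/q$ lies between positive constants there. On the real axis put
$$\beta=\tfrac12\log\frac{A}{q\circ f},\qquad w=\tfrac12\log\Big(\frac Gq\circ f\Big)=\beta-\log|f'| .\tag{6}$$

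### An expansion lemma

Let $N\ge0$ and suppose that $\mu_N=y^{-2N}\mu$ is a finite measure. Expanding the kernel in (4) gives
$$\frac{f''}{f'}=T_N+\zeta^{2N}C_N,\qquad C_N(\zeta)=\int\frac{d\mu_N(y)}{y-\zeta},\tag{7}$$
with $T_N$ holomorphic near $0$ and real on the axis. For $x\notin\operatorname{supp}\mu$ put
$$D_N(x)=C_N'(x)=\int\frac{d\mu_N(y)}{(y-x)^2}.$$
The essential feature of the next lemma is that its errors involve $\sqrt{D_N}$ rather than $D_N$. Constants may depend on $N$.

**Lemma 3.** *For small $x\notin\operatorname{supp}\mu$,*
$$|\beta''(x)|\le C\big(1+\sqrt{D_0(x)}\big).\tag{8}$$
*If $N\ge1$ and $\mu_N$ is finite, there is a real-analytic $\beta_N$ such that $\beta-\beta_N=O(|x|^{2N+1})$ and, for small $x\notin\operatorname{supp}\mu$,*
$$|(\beta-\beta_N)'|+|x|\,|(\beta-\beta_N)''|\le C|x|^{2N+1}\big(1+\sqrt{D_N(x)}\big).\tag{9}$$

*Proof.* **Step 1: the map.** Write $\log f'=\log f_N'+E$. Here $f_N$ is conformal near $0$ and real on the axis, with $f_N(0)=0$, $f_N'(0)>0$ and $f_N''/f_N'=T_N$. Then $E$ is bounded and $E'=\zeta^{2N}C_N$.

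For $N\ge1$ we normalize $f_N'(0)$ so that $E(\zeta)=\int_0^\zeta t^{2N}C_N(t)\,dt$. This is possible because $\Theta(0)=0$. We have
$$\Big|\int_0^s\frac{t^{2N}}{1-t}\,dt\Big|\le C|s|^{2N}\log\Big(1+\frac{|s|}{|1-s|}\Big),$$
as one checks near $s=0$, $1$ and $\infty$. Therefore
$$|E(\zeta)|\le C|\zeta|^{2N}\int\log\Big(1+\frac{|\zeta|}{|\zeta-y|}\Big)d\mu_N(y),\qquad \int_{-r}^r|E|\,dx\le Cr^{2N+1}.\tag{10}$$
Since $|f'-f_N'|\le C|E|$, we get $f-f_N=O(|x|^{2N+1})$ on the axis. Off the support, Cauchy–Schwarz gives
$$|E|+|xE'|\le C|x|^{2N+1}\sqrt{D_N}.$$
So $q\circ f-q\circ f_N$ satisfies the bounds asserted for $\beta-\beta_N$. For $N=0$, (4) directly gives $|(q\circ f)''|\le C(1+\sqrt{D_0})$.

**Step 2: the functions $\alpha_i$.** We prove the same bounds for $\alpha=\alpha_i$ minus an analytic function, for every $N\ge0$. Put $g(\zeta)=1+\int|\zeta-y|^{-1}d\mu_N(y)$. By Step 1,
$$|E|+|E'|\le C|\zeta|^{2N}g .$$
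This bound and the desired conclusion are unaffected by the analytic change of variable $\zeta\mapsto f_N(\zeta)$, with $\mu_N$ replaced by its image. We may therefore suppose that $f_N$ is the identity.

Take a cutoff $\chi$, even in $\eta$ and equal to $1$ near $0$. With $v=v_i$, set
$$\sigma=\lambda\chi\,(|f'|^2-1)\,v/\eta .$$
By Lemma 2, $v/\eta\in C^1$, so $|\partial_\xi\sigma|\le C|\zeta|^{2N}g$. Near $0$ we have $(-\Delta-\lambda)v=\eta\sigma$.

Let $\Gamma$ be a real radial fundamental solution of $-\Delta-\lambda$. Then $v-\Gamma*(\eta\sigma)$ is analytic near $0$. Differentiating in $\eta$, and then in $\xi$, gives
$$\alpha'(x)=\text{analytic}+\iint K(x-\xi,\eta)\,\partial_\xi\sigma(\zeta)\,d\xi\,d\eta,\qquad K=-\eta\,\partial_\eta\Gamma .$$
On bounded sets, $|\partial_\xi^lK(\zeta)|\le C_l|\zeta|^{-l}$ for all $l\ge0$.

Expand $K(x-\xi,\eta)$ in $x$ at $0$ to degree $2N$. The coefficients are integrable against $\partial_\xi\sigma$, because $g$ is locally integrable. The remainder $R(x,\zeta)$ satisfies
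$$|R|\le C\frac{|x|^{2N}}{|\zeta|^{2N}},\qquad |R|+|x|\,|\partial_xR|\le C\frac{|x|^{2N+1}}{|\zeta|^{2N}|\zeta-x|}.$$
For $|\zeta|\ge2|x|$ this is Taylor's formula. For $|\zeta|<2|x|$, estimate each term separately and use $|\zeta-x|\le3|x|$.

The first bound gives $\alpha=\text{analytic}+O(|x|^{2N+1})$. The second gives the analogue of (9), since
$$\iint_{\operatorname{supp}\chi}\frac{g(\zeta)}{|\zeta-x|}\,d\xi\,d\eta\le C+C\int\big|\log|y-x|\big|\,d\mu_N(y)\le C\big(1+\sqrt{D_N(x)}\big).$$

**Step 3.** Near $0$, $\beta$ is an analytic function of the $\alpha_i$ and of $q\circ f$, all of which have bounded first derivatives. The chain rule finishes the proof. ∎

## 5. Accumulating segments force infinite-order flatness

**Proposition 4.** *Suppose infinitely many gaps accumulate at $0$. Then there is a constant $c_0>0$ such that, for some $r>0$ and every $N$,*
$$\int_{-r}^r\Big(|\Theta(x)|+\Big|\frac Gq(f(x))-c_0\Big|\Big)\frac{dx}{|x|^N}<\infty .\tag{11}$$

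*Proof.* By Proposition 1, $w$ has local minima at points $x_j\notin\operatorname{supp}\mu$ with $x_j\to0$. On a gap, $(\log|f'|)'=f''/f'$. So (6) gives
$$\frac{f''}{f'}(x_j)=\beta'(x_j),\qquad \Big(\frac{f''}{f'}\Big)'(x_j)\le\beta''(x_j).\tag{12}$$
We prove by induction that
$$\mu_N\text{ is finite and }\sup_jD_N(x_j)<\infty.\tag{$I_N$}$$

By (4), (8) and (12), $D_0(x_j)\le C(1+\sqrt{D_0(x_j)})$. This proves $(I_0)$.

Assume $(I_{N-1})$. The functions $y\mapsto1/(y-x_j)$ are bounded in $L^2(\mu_{N-1})$ and converge almost everywhere to $1/y$. By Fatou's lemma $\mu_N$ is finite. Moreover
$$k_j(y)=\frac1{y-x_j}-\frac1y=\frac{x_j}{y(y-x_j)}$$
tends weakly to $0$ in $L^2(\mu_{N-1})$. Consequently
$$x_j^2D_N(x_j)=\int k_j^2\,d\mu_{N-1}=O(1),\qquad x_jC_N(x_j)=\int\frac{k_j}{y}\,d\mu_{N-1}=o(1).$$
Insert these facts, with (7) and (9), into the equality in (12). We obtain $(T_N-\beta_N')(x_j)=o(|x_j|^{2N-1})$. As this function is analytic,
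$$T_N-\beta_N'=x^{2N}H\tag{13}$$
with $H$ analytic.

Now (12) says that, at $x=x_j$,
$$x^{2N}(H+C_N)=(\beta-\beta_N)',$$
$$2Nx^{2N-1}(H+C_N)+x^{2N}(H'+D_N)\le(\beta-\beta_N)''.$$
Substitute the first line into the second, divide by $x^{2N}>0$, and use (9). This yields
$$D_N(x_j)\le C\big(1+\sqrt{D_N(x_j)}\big),$$
which proves $(I_N)$.

Since every $\mu_N$ is finite, $\Theta=O(|x|^{2N})$ for every $N$. By (13), $\beta_N-\log f_N'=c_N+O(|x|^{2N+1})$ for a constant $c_N$. Hence
$$|w-c_N|\le C|x|^{2N+1}+|E|,$$
and (10) gives $\int_{-r}^r|w-c_N|\le Cr^{2N+1}$ for small $r$. This forces all the $c_N$ to coincide. Since $w$ is bounded, summing over dyadic intervals gives (11) with $c_0=e^{2c_N}$. ∎

## 6. Unique continuation and the proof of Theorem A

The next lemma replaces the gradient of an eigenfunction by a holomorphic function. The boundary error is small compared with the tangent angle.

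**Lemma 5.** *For each eigenfunction $u$ there is a bounded holomorphic function $W$ on $\Omega$ such that, at almost every $z\in\partial\Omega$ near $0$,*
$$W^2=|\nabla u|^2e^{-2i\Theta}+O(|z|\,|\Theta|),$$
*where $\Theta$ is the tangent angle at $z$.*

*Proof.* Let $\lambda$ be the eigenvalue and put $\varphi=2i\,\partial_zu$. Since $\nabla u$ is normal to the boundary, $\varphi^2=|\nabla u|^2e^{-2i\Theta}$ there. With $J_0$ the Bessel function, put
$$R(z;t,\bar t)=J_0\Big(\sqrt{\lambda(z-t)(z-\bar t)}\Big).$$
This is entire in its three arguments and satisfies $R_{t\bar t}=-\frac\lambda4R$. The function $u$ satisfies the same equation. So for fixed $z$ the form
$$\varpi_z=R\,u_t\,dt+u\,R_{\bar t}\,d\bar t$$
is closed in $\Omega$, with bounded coefficients.

Define $\Phi(z)=2i\int_0^z\varpi_z$. At $t=z$ we have $R=1$ and $R_{\bar t}=0$. Hence $\Phi$ is holomorphic, with bounded derivative
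$$\Phi'(z)=\varphi(z)+2i\int_0^z\partial_z\varpi_z .$$
Move the path to the boundary, where $u=0$. For a.e. boundary point $z$ near $0$,
$$\Phi'(z)=\varphi(z)+\int_0^z\partial_zR(z;t,\bar t)\,\varphi(t)\,dt.\tag{14}$$

Let $L(s)=\frac d{ds}J_0(\sqrt\lambda\,s)$. Then $\partial_zR(z;t,\bar t)=L(z-t)+O(\operatorname{Im}t)$. Define $W$ by the Volterra equation
$$W(z)+\int_0^zL(z-t)W(t)\,dt=\Phi'(z).\tag{15}$$
Its Neumann series, with integration along segments from $0$, converges uniformly in $\Omega$ to a bounded holomorphic function. By Cauchy's theorem, (15) also holds for boundary values, with integration along the boundary.

By convexity, $\operatorname{Im}t\le\operatorname{Im}z\le C|z||\Theta|$ on the boundary arc from $0$ to $z$. Subtracting (14) from (15) and applying Gronwall's inequality gives $|W-\varphi|\le C|z||\Theta|$. ∎

**There are finitely many gaps.** Otherwise they accumulate at a point of $S$, which we take as $0$, and (11) holds. Let $W_i$ correspond to $u_i$ by Lemma 5. Let $\hat q$ be the holomorphic extension near $0$ of the restriction of $q$ to the real axis. On the boundary, $|q-\hat q|\le C\operatorname{Im}z\le C|z||\Theta|$. The function
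$$\Psi=\Big(\hat q^{-1}\sum_i\epsilon_iW_i^2\Big)\circ f-c_0$$
is bounded and holomorphic in a half-disc, with boundary values
$$\Psi(x)=\frac Gq(f(x))\,e^{-2i\Theta(x)}-c_0+O(|x|\,|\Theta(x)|).$$
Recall that $G/q$ is bounded below and that $x\,\Theta(x)\ge0$. So for a fixed small $r$ and some $c>0$,
$$-\operatorname{sign}(x)\operatorname{Im}\Psi(x)\ge c\,|\Theta(x)|\qquad\text{for a.e. }|x|<r .$$

Apply Cauchy's theorem to $\Psi(\zeta)(\zeta+i\varepsilon)^{-2N-1}$ on the half-disc of radius $r$. By (11) and dominated convergence we may let $\varepsilon\downarrow0$. Taking imaginary parts,
$$c\int_{-r}^r\frac{|\Theta(x)|}{|x|^{2N+1}}\,dx\le\pi\|\Psi\|_\infty\,r^{-2N}\qquad\text{for every }N .$$
Here $c$, $r$ and $\Psi$ do not depend on $N$. Letting $N\to\infty$ gives $\Theta=0$ on $(-r,r)$, which contradicts $0\in\operatorname{supp}\mu$.

Since $\kappa_p$ has no atoms, $S$ is therefore the whole boundary or a finite union of nondegenerate closed arcs. These arcs contain no segments.

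**The arcs are analytic.** Near an interior point of an arc, item 1 of Proposition 1 reads
$$\log|f'|=\beta\quad(b=0),\qquad\qquad b\,\Theta'=\frac A{|f'|}-|f'|\,q\circ f\quad(b>0).$$
In both cases $\log f'$ is Hölder continuous up to the axis. If $f'\in C^{l,\gamma}$, then (5) gives $A\in C^{l+1,\gamma}$, and the boundary condition gives $f'\in C^{l+1,\gamma}$. So $f$ is smooth.

Write $f=X+iY$. The unknowns $(v_i,X,Y)$ solve the analytic elliptic system formed by (5) and $\Delta X=\Delta Y=0$. The boundary conditions are $v_i=0$, $X_\xi=Y_\eta$, and the condition displayed above, with $f'=X_\xi+iY_\xi$.

Freeze the principal part of the linearization at a point, rotating so that $f'>0$ there, and consider solutions that oscillate in $\xi$ and decay in $\eta$. The Dirichlet conditions give $\dot v_i=0$. The last condition then gives $\dot X_\xi=0$ if $b=0$, and $\dot Y_{\xi\xi}=0$ if $b>0$. With $\dot X_\xi=\dot Y_\eta$, both cases give $\dot X=\dot Y=0$. So the complementing condition holds.

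By Morrey's theorem [M, §6.8], smooth solutions of analytic elliptic systems with analytic complementing boundary conditions are analytic up to the boundary. Thus the arc is analytic.

**The junctions are $C^{1,1/2}$.** If $b>0$, the curvature is bounded by Proposition 1. Let $b=0$, and suppose that $x>0$ corresponds to an arc and $x<0$ to a gap.

The function $\Lambda(s)=\log f'(s^2)$ is bounded and holomorphic in a quarter-disc, and real on the imaginary axis. It extends by reflection to a half-disc, where $\operatorname{Re}\Lambda(s)=\beta(s^2)$ on the real axis. Since $\beta$ is Lipschitz, $\Lambda$ is Hölder continuous, and hence so is $f'$.

Then $\beta\in C^{1,\gamma}$ for some $\gamma>0$, so $\Lambda$ is Lipschitz. Therefore $\log f'(\zeta)=\Lambda(\sqrt\zeta)$ is $C^{1/2}$, and $\partial\Omega$ is $C^{1,1/2}$. This proves Theorem A. ∎

## 7. Proof of Theorem C

We construct a family of strictly convex problems, for which the first-order condition characterizes the minimizer. We then show that an arbitrarily small smooth perturbation can create a very sharp bend inside a segment.

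### Semiconvexity in the gauge

**Lemma 6.** *For $0<a<1$ there is $C_0$ such that $p\mapsto\lambda_1(\Omega_p)+C_0\int p^2d\theta$ is convex on $\{p:\ \kappa_p\ge0,\ a\le p\le1/a\}$.*

*Proof.* By mollification, it suffices to prove $\ddot\lambda\ge-C\|v\|_{L^2}^2$ along a segment $p+tv$ of smooth convex domains in this class. Let $u>0$ be the normalized first eigenfunction. Uniformly in the class,
$$|\nabla u|\le C,\qquad u(0)\ge c,\qquad \lambda_2-\lambda_1\ge c.$$
Put $Y=x\cdot\nabla u$. Then
$$(\Delta+\lambda)\dot u=-\dot\lambda u,\qquad(\Delta+\lambda)Y=-2\lambda u,\qquad \dot u=\frac vp\,Y\ \text{ on }\partial\Omega .$$
Hadamard's formula is $\dot\lambda=\int|\nabla u|^2p^{-3}v\,d\theta$, so $|\dot\lambda|\le C\|v\|_{L^2}$. Differentiating it, with $\psi=\dot u/Y$ near the boundary, gives
$$\ddot\lambda=-\int|\nabla u|^2p^{-4}v^2\,d\theta+2\int_{\partial\Omega}Y^2\psi\,\partial_\nu\psi\,ds .\tag{16}$$

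The function $u$ is log-concave [BL], so $Y\le-u$ where $u\le u(0)/e$. Also $Y<0$ on $\partial\Omega$, by Hopf's lemma. Choose a cutoff $\chi$, a function of $u/u(0)$, supported in this region and equal to $1$ near $\partial\Omega$, with $|\nabla\chi|\le C$. Since
$$\operatorname{div}(Y^2\nabla\psi)=-\dot\lambda uY+2\lambda u\dot u,$$
the last integral in (16) equals
$$\int_\Omega\Big(\chi^2Y^2|\nabla\psi|^2+2\chi\psi Y^2\nabla\chi\cdot\nabla\psi-\chi^2\dot\lambda u\dot u+2\lambda\chi^2\frac uY\dot u^2\Big).$$
Completing the square shows that this is at least $-C\|\dot u\|_{L^2}^2-C\dot\lambda^2$.

To bound $\dot u$, note that $\dot u\perp u$, and solve $-(\Delta+\lambda)\phi=\dot u$ with $\phi\in H_0^1$ and $\phi\perp u$. The spectral gap and Rellich's identity give $\|\partial_\nu\phi\|_{L^2(\partial\Omega)}\le C\|\dot u\|_{L^2}$. Green's formula gives $\|\dot u\|_{L^2}^2=-\int_{\partial\Omega}\dot u\,\partial_\nu\phi$. Hence $\|\dot u\|_{L^2}\le C\|v\|_{L^2}$. ∎

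### A family of strictly convex problems

Fix a smooth convex domain $\Omega_{p_*}$ whose boundary contains a segment. Let $G_*(\theta)>0$ be the squared boundary gradient of its normalized first eigenfunction. Choose $a$ with $a<p_*<1/a$, and take $C_0$ from Lemma 6. On a thin shell $|p-p_*(\theta)|\le\varepsilon$, define $q_*>0$ by
$$q_*(e^{i\theta}/p)\,p^{-3}=G_*p_*^{-3}-2(C_0+1)(p-p_*).$$
Extend it to a smooth positive function on $\mathbb R^2$. For smooth periodic $\varphi$, small in $C^2$, put
$$q_\varphi=q_*-\chi\,r^{-3}(\varphi''+\varphi)>0,$$
where $\chi\in C_c^\infty(\mathbb R^2\setminus\{0\})$ equals $1$ on the shell.

Let $\mathcal J_\varphi(p)=\lambda_1(\Omega_p)+\int_{\Omega_p}q_\varphi$. On the compact convex set $\{\kappa_p\ge0,\ |p-p_*|\le\varepsilon\}$,
$$\mathcal J_\varphi(p)=\mathcal J_0(p)+\int\varphi\,d\kappa_p+\text{const},$$
and this functional is strictly convex by Lemma 6. Its unique minimizer $p_\varphi$ depends continuously on $\varphi$, and equals $p_*$ for $\varphi=0$. We consider only $\varphi$ so small that $|p_\varphi-p_*|<\varepsilon/2$. Then $\Omega_{p_\varphi}$ is a strict local minimizer, and it is $C^1$ by Theorem B.

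By convexity, $p_\varphi$ is characterized by the existence of $Z_\varphi$ satisfying (3), with $b=0$, $q=q_\varphi$, and $G=|\nabla u|^2$ for the normalized first eigenfunction. The multiplier is unique, because $S$ is not contained in a pair of antipodal directions. We need two properties.

**(a)** If $\psi$ is smooth and small, $\psi=0$ on $\operatorname{supp}\kappa_{p_\varphi}$, and $Z_\varphi+\psi\ge0$, then $p_{\varphi+\psi}=p_\varphi$ and $Z_{\varphi+\psi}=Z_\varphi+\psi$. This is immediate from (3).

**(b)** If $\varphi_t\to\varphi$ in $C^\infty$, then $Z_{\varphi_t}\to Z_\varphi$ uniformly. The convergence is in $C^\infty_{\rm loc}$ on any open interval on which all $\kappa_{p_{\varphi_t}}$ vanish.

To prove (b), note that the functions $G_t$ are uniformly bounded. They converge weakly, by the volume form of Hadamard's formula and the $H^1$ convergence of the eigenfunctions. The multipliers are nonnegative with bounded means, so (3) bounds them in $W^{2,\infty}$. Every limit is a multiplier for $p_\varphi$, hence equals $Z_\varphi$. The last assertion follows by reflecting the eigenfunctions across the segments.

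Let $\mathcal D$ be the set of $\varphi$ in a small open $C^2$ ball for which both $\kappa_{p_\varphi}$ and $Z_\varphi$ vanish on some common open interval. It contains $0$.

**Lemma 7.** *For every $M$, those $\varphi\in\mathcal D$ with $[\Omega_{p_\varphi}]_\omega>M$ are $C^\infty$-dense in $\mathcal D$.*

This implies Theorem C. Indeed, normals converge uniformly when $C^1$ convex domains converge to a $C^1$ convex domain, so the condition $[\Omega_{p_\varphi}]_\omega>M$ is open. Baire's theorem in the $C^\infty$ closure of $\mathcal D$ then gives $\varphi$ with $[\Omega_{p_\varphi}]_\omega=\infty$.

*Proof of Lemma 7.* **Step 1: the perturbation.** Let $\varphi\in\mathcal D$, with interval $I$. Choose an interval $I'\Subset I$, a point $\theta_1\in I'$, and a nonnegative $\psi\in C_c^\infty(I)$ with
$$\psi>0\ \text{ on }I'\setminus\{\theta_1\},\qquad\psi(\theta_1)=0<\psi''(\theta_1).$$
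Choose $\chi_1,\chi_2\in C_c^\infty(I';[0,1])$ with disjoint supports, such that $\chi_1=1$ near $\theta_1$ and $\chi_2=1$ on some interval. Multiplying $\psi$ by a small constant, we make $\psi$ and $\chi_2\psi$ as small as we wish in $C^\infty$.

For $t\geq0$ put $\varphi_t=\varphi+\psi-t\chi_1$, and write $p_t,\Omega_t,Z_t,G_t,q_t$ for the associated objects. By (a), $p_0=p_\varphi$ and $Z_0=\psi$ on $I$. By (b), for small $t$ the measure $\kappa_{p_t}$ vanishes near any given compact subset of $I'\setminus\{\theta_1\}$.

So $\chi_2Z_t\to\chi_2\psi$ in $C^\infty$. By (a), $\varphi_t-\chi_2Z_t$ belongs to $\mathcal D$ and has minimizer $p_t$. It is as close to $\varphi$ as we wish. It remains to show that $[\Omega_t]_\omega\to\infty$ as $t\downarrow0$.

**Step 2: a bend appears.** For $t>0$ we have $\int\chi_1\,d\kappa_{p_t}>0$. Otherwise
$$\mathcal J_{\varphi_t}(p_t)-\mathcal J_{\varphi_t}(p_0)=\mathcal J_{\varphi_0}(p_t)-\mathcal J_{\varphi_0}(p_0)\ge0 ,$$
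so $p_t=p_0$. Then $Z_t=Z_0-t\chi_1$, which is negative at $\theta_1$.

Let $\Gamma_t\subset\partial\Omega_t$ be the smallest closed arc carrying all the curvature near $\theta_1$. It is nondegenerate, and it shrinks to the point $z_1\in\partial\Omega_0$ with angle $\theta_1$. Both $Z_t$ and $Z_t'$ vanish at its ends. Multiplying (3) by $\cos(\theta-\theta_1)$ and integrating over this arc gives
$$\frac1{|\Gamma_t|}\int_{\Gamma_t}G_t\,ds\longrightarrow q_0(z_1)=G_0(z_1)-p_0(\theta_1)^3\psi''(\theta_1)<G_0(z_1).\tag{17}$$

**Step 3: the bend is exponentially sharp.** Let $f_t$ map the unit disc conformally onto $\Omega_t$, with $f_t(0)=0$ and $f_t'(0)>0$. Then $f_t\to f_0$ uniformly on the closed disc, and
$$\log|f_t'(\zeta)|=\log f_t'(0)-\int\log|\zeta-y|\,d\mu_t(y).$$
Here $\pi\mu_t$ is the turning measure of the tangent, pulled back to the unit circle, and $\mu_t\to\mu_0$ weakly.

The arc $E_t=f_t^{-1}(\Gamma_t)$ shrinks to $\zeta_1=f_0^{-1}(z_1)$. Let $\delta_t$ be its length and $m_t=\mu_t(E_t)$; both tend to $0$. Since $\mu_t$ has no other mass in a fixed neighbourhood of $\zeta_1$, on $E_t$ we have
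$$|f_t'|=(1+o(1))\,|f_0'(\zeta_1)|\exp\Big(-\int_{E_t}\log|\zeta-y|\,d\mu_t(y)\Big).$$
Write $\langle\cdot\rangle$ for the mean over $E_t$. Jensen's inequality gives
$$\langle|f_t'|\rangle\le(1+o(1))\,|f_0'(\zeta_1)|\,\delta_t^{-m_t}.\tag{18}$$

Let $u_t$ be the normalized first eigenfunction of $\Omega_t$, and put $\alpha_t=|\nabla(u_t\circ f_t)|$ on the circle. It is the integral over the disc of the Poisson kernel against the positive function $\lambda_1(\Omega_t)|f_t'|^2\,u_t\circ f_t$. By Fatou's lemma,
$$\liminf_{t\to0}\ \inf_{E_t}\alpha_t^2\ge G_0(z_1)\,|f_0'(\zeta_1)|^2 .$$
Using (18) and $\langle1/|f_t'|\rangle\ge1/\langle|f_t'|\rangle$, we get
$$\frac1{|\Gamma_t|}\int_{\Gamma_t}G_t\,ds=\frac{\langle\alpha_t^2/|f_t'|\rangle}{\langle|f_t'|\rangle}\ge\big(G_0(z_1)-o(1)\big)\,\delta_t^{2m_t}.$$
Comparison with (17) yields $m_t\log(1/\delta_t)\ge c>0$.

The normal turns by $\pi m_t$ along $\Gamma_t$. By (18), $|\Gamma_t|\le\sqrt{\delta_t}$ for small $t$. Therefore
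$$[\Omega_t]_\omega\ge\frac{c}{\omega(\sqrt{\delta_t})\,\log(1/\delta_t)}\longrightarrow\infty .\qquad∎$$

## References

[BR] M. S. Baouendi, L. P. Rothschild, *A local Hopf lemma and unique continuation for harmonic functions*, Internat. Math. Res. Notices (1993).

[BL] H. J. Brascamp, E. H. Lieb, *On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems*, J. Funct. Anal. 22 (1976).

[B] D. Bucur, *Regularity of optimal convex shapes*, J. Convex Anal. 10 (2003), 501–516.

[C] F. H. Clarke, *Optimization and Nonsmooth Analysis*, Wiley, 1983.

[HO] A. Henrot, E. Oudet, *Minimizing the second eigenvalue of the Laplace operator with Dirichlet boundary conditions*, Arch. Ration. Mech. Anal. 169 (2003), 73–87.

[HP] A. Henrot, M. Pierre, *Variation et optimisation de formes*, Springer, 2005.

[L] J. Lamboley, *About Hölder-regularity of the convex shape minimizing $\lambda_2$*, arXiv:1010.6239.

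[LN] J. Lamboley, A. Novruzi, *Polygons as optimal shapes with convexity constraint*, SIAM J. Control Optim. 48 (2009/10).

[LNP] J. Lamboley, A. Novruzi, M. Pierre, *Regularity and singularities of optimal convex shapes in the plane*, Arch. Ration. Mech. Anal. 205 (2012); arXiv:1112.3054.

[LNP2] J. Lamboley, A. Novruzi, M. Pierre, *Polygons as maximizers of Dirichlet energy or first eigenvalue of Dirichlet-Laplacian among convex planar domains*, preprint, 2021.

[LP] J. Lamboley, R. Prunier, *Regularity in shape optimization under convexity constraint*, arXiv:2204.09317.

[M] C. B. Morrey, *Multiple Integrals in the Calculus of Variations*, Springer, 1966.

[Po] Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.

[T] B. A. Troesch, *Elliptical membranes with smallest second eigenvalue*, Math. Comp. 27 (1973).

[V] I. N. Vekua, *New Methods for Solving Elliptic Equations*, North-Holland, 1967.
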